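# Tame convex optimization needs only log log(1/ε) oracle calls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm for convex minimization that uses only values and subgradients and converges doubly exponentially on every semialgebraic or subanalytic problem, with every oracle call counted. It needs no smoothness, growth condition, uniqueness, strict complementarity, or knowledge of the optimal value. The bound is uniform: on any family of problems definable in a polynomially bounded o-minimal structure, the algorithm certifies accuracy $\varepsilon$ in $O(\log\log(1/\varepsilon))$ calls, without being told the family. No deterministic method achieves a better order on all such problems. The proof shows that tame convex functions are nearly affinely self-similar at most scales, and that the generator of this self-similarity can be found by solving one linear system.

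## 1. Introduction

Khanh, Mordukhovich, Phat and Tran [9] develop globally and superlinearly convergent Newton methods for nonsmooth problems. They assume a positive definite generalized Hessian, and they leave the removal of positive definiteness for convex composite problems as future work.

Behind this lies a question that goes back to the 1970s [15]: can a black-box method for nonsmooth convex minimization converge as fast as Newton's method? Some restriction is necessary, since the worst-case oracle complexity over all convex functions of $n$ variables is $\Theta(n\log(1/\varepsilon))$ [17]. We show that tameness is enough.

### Previous results

The strongest results known to me are the following.

- The $\mathcal{VU}$-algorithm of Mifflin and Sagastizábal [14] is superlinear under structural and second-order assumptions. The rate counts only serious steps.
- Lewis and Wylie [12] prove local multistep quadratic convergence for strongly convex finite maxima of smooth functions. They need Hessians, affinely independent active gradients, strict complementarity, and an initial point in each active region.
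- Charisopoulos and Davis [3] obtain superlinear convergence from subgradients for semismooth functions with sharp growth and known optimal value. They ask whether the optimal value can be dispensed with.
- Gebken and Ulbrich [7] treat lower-$C^2$ functions with an isolated minimizer of growth order $p$, using derivatives of order at least $p$. Their superlinear rate counts serious steps in general, and oracle calls for finite maxima. Their globalization covers certain finite maxima with sharp or quadratic growth.
- Under quadratic growth, the first-order methods of Davis and Jiang [5] and Zhang and Sra [20] achieve nearly linear or linear rates on structured classes.

For explicitly given composite problems, Nghia, Vo and Vu [18] remove strict complementarity for polyhedral regularizers, but require tilt stability. Lee and Wright [11] allow nonisolated solutions under a Hölder error bound of exponent greater than $1/2$, solving a composite subproblem approximately at each step.

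### New results

Let $B$ be the closed Euclidean unit ball of $\mathbb R^d$, $d\ge2$. We consider
$$
\ell=\min\{z_1:z\in C\},\qquad C=\{z:\Phi(z)\le0\},\qquad B\subset C\subset RB, \tag{P}
$$
where $\Phi:\mathbb R^d\to\mathbb R$ is convex. An oracle call at $z$ returns $\Phi(z)$ and an arbitrary subgradient. No constraint qualification is imposed on $\Phi$.

A family $\mathcal F=\{\Phi_a\}$ of such problems, with common $d$ and $R$, is **tame** if the sets
$$
\{(a,z,\Phi_a(z)):|z|\le r\},\qquad r>0,
$$
are definable in one polynomially bounded o-minimal expansion of the real field [6]. We use the same term for families of objective functions and for single functions. Subject to the normalization in (P), or in Corollary 2 below, examples include:

- all convex semialgebraic functions described by at most $k$ polynomials of degree at most $k$, with arbitrary real coefficients;
- all Lasso objectives, or all functions $\lambda_{\max}(A_0+\sum x_iA_i)$, of a fixed size;
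- any single convex subanalytic function, such as a finite maximum of convex analytic functions or an $\ell_1$-regularized logistic loss.

**Theorem 1.** *There is a deterministic algorithm that, given only $d$, $R$ and the oracle, produces feasible points of* (P) *with certified bounds on their optimality gaps. For $0<\varepsilon\le1/4$, let $N(\Phi,\varepsilon)$ be the number of calls it makes before certifying a gap of at most $\varepsilon$.*

*(a) For every convex $\Phi$, $\;N(\Phi,\varepsilon)=O\big(d^5\log d\cdot\log(dR/\varepsilon)\big)$.*

*(b) For every tame family $\mathcal F$ there is a constant $c_{\mathcal F}$ such that*
$$
\sup_{\Phi\in\mathcal F}N(\Phi,\varepsilon)\le c_{\mathcal F}\log\log(1/\varepsilon).
$$

Part (b) is a global worst-case bound. One constant serves all members of the family, including degenerate ones and those arbitrarily close to degeneracy.

**Corollary 2.** *Theorem 1 applies to minimizing a convex $f:\mathbb R^n\to\mathbb R$ over the unit ball, provided $|f|\le1$ there. If $f$ is tame, with minimum $f^*$ and solution set $S$ on that ball, there are $c>0$ and $q>1$ such that the point $x_N$ available after $N$ calls satisfies*
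$$
f(x_N)-f^*\le c\,e^{-q^N},\qquad \operatorname{dist}(x_N,S)\le c\,e^{-q^N}.
$$

The next corollary gives, by a different algorithm, superlinear convergence in the semidefinite case raised in [9].

**Corollary 3.** *Let $A$ be symmetric positive semidefinite, and let $g:\mathbb R^n\to(-\infty,\infty]$ be proper, lower semicontinuous, convex and semialgebraic. Suppose a ball containing a minimizer of $\frac12\langle Ax,x\rangle+\langle b,x\rangle+g(x)$ is known. Then $N$ evaluations of $g$ and its proximal map give a point within distance $c\,e^{-q^N}$ of the solution set, for some $c>0$ and $q>1$.*

The doubly exponential rate is optimal, even for analytic functions of one variable. The following is a variant of the classical order bounds for root finding [2].

**Theorem 4.** *For every deterministic first-order method there is an entire function $f$, real on $\mathbb R$ with $\frac12\le f''\le\frac32$, on which the queries $x_1,x_2,\dots$ of the method satisfy*
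$$
f(x_k)-\min f\ge\tfrac14\exp(-32\cdot4^k)\qquad\text{for all }k.
$$

**Scope.** Oracle answers and arithmetic are exact. Apart from oracle calls, the algorithm uses linear algebra in dimension $O(d^2)$ and matrix exponentials. The constant $c_{\mathcal F}$ is not explicit, and I make no claim of practical efficiency. Some of the results cited above also cover nonconvex or nontame functions, which are not treated here.

### The idea

The function $\Phi(r,u,v)=|u|+v^4-r$ satisfies Euler's identity $\langle\nabla\Phi,V\rangle=\Phi$ with $V=(r,u,v/4)$. The flow of $-V$ preserves $\{\Phi\le0\}$ and contracts it to its lowest point. The identity is linear in the coefficients of $V$, so $V$ can be learned from oracle answers.

In general the ratio $\langle\nabla\Phi,V\rangle/\Phi$ is not constant. For example, $v_+^4+(|u|-v)_+^2$ has degree four in one region and leading degree two in another. We prove that, at most scales, there is an affine field for which this ratio nearly agrees at suitable pairs of points where $\Phi$ has comparable values. The algorithm finds $O(d^2)$ such pairs, solves for $V$, and follows its flow for a long time.

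Three ingredients have precedents. Bounding the number of irregular scales is the principle of quantitative differentiation [4]. Collecting independent linear equations one at a time resembles [3]. The step control resembles quadratic interval refinement [1]. For explicitly given polynomial data, bounds with $\log\log(1/\varepsilon)$ dependence are due to Renegar [19].

## 2. Preliminaries

Put $\rho=2d^2$. The letter $\kappa$ denotes a positive constant that depends only on $d$ and may change from line to line.

### Definability

We use the following standard facts [6].

**(O1)** Sets described by first-order formulas in definable sets are definable. A definable family of nonempty sets has a definable selection.

**(O2)** In a definable family of subsets of $\mathbb R$, the number of connected components is bounded. In a uniformly bounded definable family of functions on intervals, the total variation is bounded.

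**(O3)** If $F:Y\times[1,\infty)\to(0,\infty)$ is definable in a polynomially bounded structure, then $F(y,r)\sim c(y)r^{p(y)}$ as $r\to\infty$, where $c(y)>0$ and $p$ takes only finitely many values [16, Proposition 5.2].

**Lemma 5.** *For a definable family of functions $\chi_a:(0,2]\to(0,\infty)$ there is an integer $P\ge1$ such that, for every $a$,*
$$
\chi_a(4\cdot2^{-j})\le P\chi_a(2^{-j})
$$
*holds for all but at most $P$ integers $j\ge1$.*

*Proof.* Let $Z(a,r)=\{\zeta\in(0,\frac12]:\chi_a(4\zeta)>r\chi_a(\zeta)\}$. We claim that for some $X,r\ge1$, no set $Z(a,r)$ contains an interval $[\zeta,X\zeta]$.

Otherwise, select such $a=a(X,r)$ and $\zeta=\zeta(X,r)$ definably, and put
$$
F((X,y),r)=\chi_{a(X,r)}\big(y\,\zeta(X,r)\big),\qquad 1\le y\le4X.
$$
For $y\le X$ we have $F((X,4y),r)>rF((X,y),r)$. With $X=4^k$, the exponents at $y=1,4,\dots,4^k$ are therefore distinct. For large $k$ this contradicts (O3).

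With $X,r$ as claimed, each component of $Z(a,r)$ contains boundedly many numbers $2^{-j}$. The number of components is bounded by (O2). ∎

### Triangular maps and frames

Let $\mathbb G$ be the group of maps $z\mapsto Lz+b$ with $L$ lower triangular and with positive diagonal. Every ellipsoid is $F(B)$ for exactly one $F\in\mathbb G$. A change of coordinates in $\mathbb G$ replaces $z_1$ by an increasing affine function of $z_1$, so it preserves the objective of (P).

A **field** is an affine map $V(z)=Mz+b$ with $M$ lower triangular. Its norm $\|V\|$ is the Euclidean norm of its list of coefficients. Its flow is denoted by $\exp(uV)\in\mathbb G$. Every $S\in\mathbb G$ equals $\exp V$ for a unique field $V=\log S$, which depends continuously on $S$. In homogeneous coordinates this is the principal matrix logarithm. By compactness,
$$
\Lambda=\max\{\|\log S\|:S\in\mathbb G,\ S(B)\subset\rho B,\ \det S\ge e^{-d}\}
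$$
is finite.

A **frame** of a convex body $K$ is an $F\in\mathbb G$ with $F(B)\subset K\subset F(\rho B)$. Working in the frame means replacing $\Phi,C,K$ by $\Phi\circ F,F^{-1}C,F^{-1}K$, and keeping their names.

We use the shallow-cut ellipsoid method [8, §§3.3 and 4.6] in the following form.

**Rounding.** *Given $0<r\le R'$ and a separation oracle for a closed convex set $Q\subset R'B$, one can, in $O(d^3\log(2R'/r))$ calls, either find a frame of $Q$ or conclude that $Q$ contains no ball of radius $r$.*

Indeed, maintain an ellipsoid containing $Q$. In coordinates where it is $B$, test the points $\pm e_i/(2d)$. If all lie in $Q$, then $B/\rho\subset Q\subset B$. Otherwise a shallow cut reduces the volume by a factor $1-\Omega(1/d)$. The oracle for $\Phi$ supplies all the separation oracles needed below.

### Caps

For $0<t\le1-\ell$, the **cap of depth $t$** is
$$
K(t)=C\cap\{z_1\le\ell+t\}.
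$$
Its width in the first coordinate is exactly $t$. Depth is always measured in the original coordinates.

The algorithm stores the level $\ell+t$ and a frame $z\mapsto Lz+b$ of $K(t)$. It does not know $\ell$ or $t$. The center $b$ is feasible, and
$$
b_1-\ell\le\rho L_{11}\le\rho t/2. \tag{1}
$$
Thus $\rho L_{11}$ is a certified bound on the gap. In the frame,
$$
B\subset K=C\cap\{z_1\le\tau\}\subset\rho B,\qquad\tau\ge1, \tag{2}
$$
where $\tau$ is known.

## 3. Self-similarity at most scales

Let $0<\gamma<1$. In a given frame, call $y,y'\in2\rho B$ a **$\gamma$-flat pair** if $\Phi(y),\Phi(y')>0$ and
$$
\Phi\le\gamma^{-1}\min\{\Phi(y),\Phi(y')\}\quad\text{on }(y+\gamma B)\cup(y'+\gamma B).
$$

Call a depth $t$ **$\gamma$-good** if, in every frame of $K=K(t)$, there is a field $V$ with the following properties.

**(G1)** $\|V\|\le\Lambda$, and $V_1(z)=z_1-\lambda$ for some $\lambda\le-1$.

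**(G2)** $\operatorname{dist}(z\pm\gamma^2V(z),C)\le\gamma^3$ for all $z\in K$.

**(G3)** For every $\gamma$-flat pair $y,y'$ and all $g\in\partial\Phi(y)$, $g'\in\partial\Phi(y')$,
$$
\left|\frac{\langle g,V(y)\rangle}{\Phi(y)}-\frac{\langle g',V(y')\rangle}{\Phi(y')}\right|\le\gamma.
$$

Otherwise call $t$ **$\gamma$-bad**.

**Theorem 6.** *For every tame family there are $m,p,\gamma_0>0$ such that, for every member and every $\gamma\le\gamma_0$, the set $\{\log t:t\text{ is }\gamma\text{-bad}\}$ is a union of at most $m$ intervals, each of length at most $p\log(1/\gamma)$.*

*Proof.* Frames of caps map $B$ into $RB$, so goodness involves $\Phi_a$ only on a fixed bounded set. Hence the set of bad triples $(a,\gamma,t)$ is definable, and (O2) gives $m$.

Let $\Gamma(\gamma)$ be the supremum of $t'/t$ over all members and all intervals $[t,t']$ of $\gamma$-bad depths, or $1$ if there are none. It suffices to show that $\Gamma(\gamma)<\infty$ for all small $\gamma$. Then $\Gamma$ is a definable function, and (O3) gives $\Gamma(\gamma)\le\gamma^{-p}$ for small $\gamma$.

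Fix $\gamma$, small in terms of $d$, and suppose $\Gamma(\gamma)=\infty$.

*Step 1: intervals on which the shape is almost constant.* For a convex body $K$, let $J(K)\in\mathbb G$ map $B$ onto the inscribed ellipsoid of maximal volume. By John's theorem [10], $B\subset J(K)^{-1}K\subset dB$. Since this ellipsoid is unique, $J$ is continuous in the Hausdorff metric, and $J(TK)=TJ(K)$ for $T\in\mathbb G$.

Write $J_{a,t}=J(K_a(t))$ and $\Phi^+=\max(\Phi,0)$. For $x,x'\in\mathbb Q^d$ consider
$$
\alpha_x(a,t)=\operatorname{dist}\big(x,J_{a,t}^{-1}K_a(t)\big),\qquad
\beta_{x,x'}(a,t)=\frac{\Phi_a^+(J_{a,t}x)}{\Phi_a^+(J_{a,t}x)+\Phi_a^+(J_{a,t}x')},
$$
with $0/0=0$. These are countably many bounded definable functions. By (O2), each has total variation in $t$ bounded uniformly in $a$.

Enumerate them. A long bad interval contains many disjoint intervals of the form $[e^{-2}t,t]$. If there are enough, then on one of them each of the first $j$ functions oscillates by at most $1/j$. We obtain parameters $a_j$ and bad intervals $[e^{-2}t_j,t_j]$ on which the oscillation of every $\alpha_x$ and every $\beta_{x,x'}$ tends to zero.

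*Step 2: the limit body is self-similar.* If the first coordinate ranges over $[\lambda,\tau]$ on a convex body $K$, put
$$
K^u=K\cap\{z_1\le\lambda+e^{-u}(\tau-\lambda)\},\qquad u\ge0.
$$
This operation is continuous in $(K,u)$, commutes with $\mathbb G$, and satisfies $(K^u)^v=K^{u+v}$. Also, $K^u$ contains a homothetic copy of $K$ with ratio $e^{-u}$.

Use $J_{a_j,t_j}$ as coordinates for the $j$th problem. Denote its function by $\Phi_j$ and its cap of depth $t_j$ by $K_j$. Passing to a subsequence, $K_j\to K$, where $J(K)=\mathrm{id}$. Then
$$
T_{j,u}:=J(K_j^u)\longrightarrow T_u:=J(K^u).
$$
The vanishing oscillation of the $\alpha_x$ gives $T_uK=K^u$ for $0\le u\le2$. Hence $T_uK^v=K^{u+v}$ for all $v\ge0$. Applying $J$ gives $T_uT_v=T_{u+v}$. So $(T_u)$ is a continuous one-parameter semigroup in $\mathbb G$.

The depth $e^{-1}t_j$ is bad. Choose a frame $F_j$ of $K_j^1$ in which no field satisfies (G1)–(G3). These frames are bounded and their determinants are bounded below, so we may assume $F_j\to F\in\mathbb G$. Define $Q=F^{-1}K^1$, and define the field $V$ by
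$$
S_u:=F^{-1}T_uF=\exp(-uV).
$$
Extend $S_u$ to negative $u$ by the same exponential. We will show that $V$ satisfies (G1)–(G3) in the frame $F_j$ for large $j$, a contradiction.

*Step 3: (G1) and (G2).* We have $B\subset Q\subset\rho B$ and $S_1Q=Q^1$. Thus $S_1(B)\subset\rho B$ and $\det S_1\ge e^{-d}$, so $\|V\|\le\Lambda$. The map $S_u$ contracts the first coordinate by $e^{-u}$ toward $\lambda=\min_Qz_1\le-1$. This proves (G1).

For $z\in Q$, both points $S_{\pm\gamma^2}z$ lie in $F^{-1}K$. They differ from $z\mp\gamma^2V(z)$ by at most $\kappa\gamma^4\le\gamma^3/2$. Since $F_j^{-1}K_j^1\to Q$ and $F_j^{-1}K_j\to F^{-1}K$, (G2) holds for large $j$.

*Step 4: (G3).* Suppose (G3) fails along a subsequence, at flat pairs $y_j,y_j'$. We may assume that $y_j\to y$ and $y_j'\to y'$. Put
$$
\Psi_j=\frac{\Phi_j\circ F_j}{\Phi_j(F_jy_j)}.
$$
Flatness gives $\Psi_j\le1/\gamma$ on the two balls of radius $\gamma$, and $\Psi_j\ge\gamma$ at their centers. By convexity, $\Psi_j\ge-1/\gamma$ on those balls.

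After passing to a further subsequence, $\Psi_j$ therefore converges locally uniformly to a locally convex function $\Psi$ on the union of the open balls of radius $\gamma$ about $y$ and $y'$. We may also assume that the offending subgradients, normalized in the same way, converge to subgradients of $\Psi$ at $y$ and $y'$. Both points belong to the open set $\Omega=\{\Psi>0\}$.

The vanishing oscillation of the $\beta_{x,x'}$ gives, for $0\le u\le2$,
$$
\frac{\Psi(S_uw)}{\Psi(S_uw')}=\frac{\Psi(w)}{\Psi(w')}
\qquad\text{whenever }w,w',S_uw,S_uw'\in\Omega. \tag{3}
$$
Indeed, for $w=F^{-1}x$ with $x$ rational, we have $F_j^{-1}T_{j,u}x\to S_uw$, and likewise for $w'$. This proves (3) on a dense set, and continuity gives the rest. Exchanging $(w,w')$ with $(S_uw,S_uw')$ extends (3) to $-2\le u\le0$.

Fix $w'\in\Omega$ at which $\Psi$ is differentiable. Then $\eta(u)=\Psi(S_uw')/\Psi(w')$ is differentiable at $0$. By (3), for each $w\in\Omega$ and small $|u|$,
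$$
\Psi(S_uw)=\eta(u)\Psi(w).
$$
If $g\in\partial\Psi(w)$, the function $u\mapsto\eta(u)\Psi(w)-\langle g,S_uw\rangle$ has a local minimum at $0$. Differentiating gives
$$
\frac{\langle g,V(w)\rangle}{\Psi(w)}=-\eta'(0).
$$
This value is the same at $y$ and $y'$. The discrepancies in (G3) therefore tend to zero, although each exceeds $\gamma$. This contradiction completes the proof. ∎

## 4. Finding one linear equation

Work in a frame, so that (2) holds. Let $\mathcal U$ be the space of fields whose first component is constant. Its dimension is $D=d(d+3)/2-1\le d^2$. The fields with $V_1(z)=z_1-\lambda$, $\lambda\in\mathbb R$, form a translate of $\mathcal U$.

A **probe** takes a field $U\in\mathcal U$ with $\|U\|=1$ and an integer $s\ge1$. It looks for an equation of type (G3) that detects the direction $U$. It has two stages.

### Stage 1: find where $U$ crosses the boundary

Let $u_j$ be the largest absolute value of a coefficient of the component $U_j$. Put $\omega=128\rho d^2$. Choose $\nu$ maximizing $\omega^{-\nu}u_\nu$, and write $u=u_\nu$. Since some $u_j\ge1/d$,
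$$
\omega^{-d}\le u\le1,\qquad u_j\le u/\omega\quad(j<\nu).
$$
Replace $U$ by $-U$ if necessary so that $U_1<0$ when $\nu=1$, and so that the coefficient of $z_\nu$ in $U_\nu$ is nonnegative when $\nu>1$. Choose $z^0\in\{\pm e_j/2\}$ with $|U_\nu(z^0)|\ge u/2$. Set
$$
H=\frac{8\rho}{u},\qquad\mu=\frac1{16dH},\qquad N=\left\lceil\frac{20\rho H}{\mu}\right\rceil,\qquad h=\frac HN,
$$
and define
$$
z^{k+1}=(1-h\mu)z^k+hU(z^k).
$$
Then $h\le\mu/(20\rho)$, $\;h,\mu\ge1/\kappa$, and $\log N=O(d\log d)$. Any $z^k$ can be computed by repeated squaring. We claim that
$$
z_1^k\le1\quad(0\le k\le N),\qquad|z^N|>\rho. \tag{4}
$$

While the first $\nu-1$ coordinates lie in $[-1,1]$, each moves by at most $h(\mu+du/\omega)$ per step. Since $H(\mu+du/\omega)=1/(8d)$, they stay within $1/(8d)$ of their initial values.

Let $\epsilon$ be the sign of $U_\nu(z^0)$, and put $r_k=\epsilon z_\nu^k$. Whenever $r_k\ge r_0$, we have $\epsilon U_\nu(z^k)\ge3u/8$, and hence
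$$
r_{k+1}\ge(1-h\mu)r_k+3hu/8.
$$
Because $\mu(r_0+Hu/4)\le3\rho\mu\le u/8$, induction gives $r_k\ge r_0+khu/4$. Thus $r_N\ge2\rho-\frac12>\rho$. If $\nu>1$, the first coordinate moves by at most $1/(8d)$. If $\nu=1$, it never exceeds its initial value. This proves (4).

By (2) and (4), $z^k\in K$ exactly when $\Phi(z^k)\le0$. Also $z^0\in K$ and $z^N\notin K$. Bisection finds, in $O(d\log d)$ calls, an index $k$ with $z^k\in K$ and $z^{k+1}\notin C$. Put
$$
w=(1-h\mu)z^k,\qquad v=U(z^k),\qquad y(\theta)=w+\theta hv.
$$
Then $w+h\mu B\subset K$ and $y(1)\notin C$. For $0\le\theta\le2$ we have $|y(\theta)-z^k|\le5h\rho\le\mu/4$. In particular, $y(\theta)\in2\rho B$.

Suppose that $y=y(\theta)\notin C$, with $0\le\theta\le2$, and that $g\in\partial\Phi(y)$. The subgradient inequality on $w+h\mu B$ gives $\theta h\langle g,v\rangle\ge h\mu|g|$. Since $|U(y)-v|\le\mu/4$, it follows that
$$
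\langle g,v\rangle\ge\tfrac12\mu|g|>0,\qquad
\tfrac12\langle g,v\rangle\le\langle g,U(y)\rangle\le\tfrac32\langle g,v\rangle. \tag{5}
$$

### Stage 2: find a flat pair

Let $\theta_*\in[0,1)$ be the largest zero of $\theta\mapsto\Phi(y(\theta))$. This function is positive and increasing beyond $\theta_*$. Bisection computes, with one call for each new $j$, the largest multiple $l_j$ of $2^{-j}$ not exceeding $\theta_*$. Put $\theta_j=l_j+2^{1-j}$. Then $\theta_0=2$ and
$$
2^{-j}<\theta_j-\theta_*\le2^{1-j},\qquad\theta_{j-1}-\theta_j\ge2^{-j}. \tag{6}
$$

For $j=0,1,\dots,s$, query $y_j=y(\theta_j)$, obtain $g_j\in\partial\Phi(y_j)$, and put
$$
\xi_j=g_j/\Phi(y_j),\qquad\sigma_j=\langle\xi_j,v\rangle.
$$
Stop at the first $j$ for which some $i$ with $1\le i<j$ satisfies
$$
\sigma_j\ge4\sigma_i,\qquad\Phi(y_{i-1})\le2^s\Phi(y_j). \tag{7}
$$
Return the linear functional
$$
E(V)=\frac{\langle\xi_j,V(y_j)\rangle-\langle\xi_i,V(y_i)\rangle}{|\xi_j|+|\xi_i|}.
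$$
If no such $j\le s$ exists, the probe fails. In either case it costs $O(d\log d+s)$ calls.

**Lemma 7.**

*(i) A returned functional satisfies $|E(U)|\ge1/\kappa$, and $|E(V)|\le\kappa\|V\|$ for every field $V$.*

*(ii) If $\gamma\le2^{-s}/\kappa$ and $V$ satisfies (G3), then $|E(V)|\le2\rho\gamma$.*

*(iii) For every tame family there is $s_0$ such that every probe with $s\ge s_0$ succeeds, within a number of calls bounded in terms of the family alone.*

*Proof.* (i) By (5) and (7), the numerator of $E(U)$ is at least $\sigma_j/2-3\sigma_i/2\ge\sigma_j/8$. The denominator is at most $2(\sigma_j+\sigma_i)/\mu\le5\sigma_j/(2\mu)$. Hence $|E(U)|\ge\mu/20$, for either sign of $U$. The upper bound follows from $y_i,y_j\in2\rho B$.

(ii) On the convex hull of $w+h\mu B$ and $y_{i-1}$,
$$
\Phi\le\Phi(y_{i-1})\le2^s\Phi(y_j)\le2^s\Phi(y_i).
$$
This hull contains balls about $y_i$ and $y_j$ of radius
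$$
(1-\theta_i/\theta_{i-1})h\mu\ge2^{-s-1}h\mu.
$$
So the pair is $\gamma$-flat whenever $\gamma\le2^{-s-1}h\mu$, and (G3) bounds the numerator of $E(V)$ by $\gamma$ in absolute value. Since $\Phi(0)\le0$, convexity gives $\Phi(y_j)\le\langle g_j,y_j\rangle$. Hence the denominator is at least $1/(2\rho)$.

(iii) In the original coordinates, $\chi(\zeta)=\Phi(y(\theta_*+\zeta))$ has the form $\Phi_a(x+\zeta x')$, with $x,x'$ in a fixed bounded set. The functions of this form that are positive on $(0,2]$ make up a definable family. By Lemma 5 and (6),
$$
\Phi(y_{j-1})\le P\Phi(y_j)
$$
for all but at most $P$ indices $j\ge1$.

Let $q=\lceil\log_2(8P)\rceil$. Among the first $(P+1)(q+1)$ indices there is a block $i,\dots,j=i+q$ without exceptions. Convexity and (6) give
$$
h\sigma_j\ge\frac1{\theta_j-\theta_*}\ge2^{j-1},\qquad
h\sigma_i\le\frac{\Phi(y_{i-1})-\Phi(y_i)}{(\theta_{i-1}-\theta_i)\Phi(y_i)}\le P2^i.
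$$
Thus $\sigma_j\ge4\sigma_i$. Also $\Phi(y_{i-1})\le P^{q+1}\Phi(y_j)$. For all large $s$, the probe therefore stops by index $(P+1)(q+1)$. ∎

Part (iii) is what gives the optimal order. The equation has error $O(\gamma)$, but the cost of finding it does not grow as $\gamma\to0$.

## 5. The jump

A **jump with step $s$** starts from (2) and proceeds as follows.

1. For $k=1,\dots,D$, choose a unit field $U^{(k)}\in\mathcal U$ annihilated by $E_1,\dots,E_{k-1}$. Probe it to obtain $E_k$. If a probe fails, the jump fails.
2. Find the field $\widehat V$, with first component of the form $z_1-\widehat\lambda$, that satisfies $E_1(\widehat V)=\dots=E_D(\widehat V)=0$.
3. Change coordinates by $\exp(-s\widehat V)$. The feasible set becomes $C'=\exp(s\widehat V)C$. Put $K'=C'\cap\{z_1\le\tau-\frac12\}$.
4. Apply Rounding to $K'\cap5\rho^2B$ with $r=\frac12$. Accept if $e^{s/2}\ge5\rho^2$ and it returns a frame $z\mapsto Lz+b$ with $|b|+\rho\|L\|_{\rm op}<5\rho^2$. Otherwise the jump fails.

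Step 2 is a $D\times D$ linear system. By Lemma 7(i), its rows have norm at most $\kappa$, and each has distance at least $1/\kappa$ from the span of the preceding rows. Its determinant is therefore bounded away from zero. So the system is nonsingular, and its inverse has norm at most $\kappa$.

A jump costs $O(d^3\log d+d^2s)$ calls. On a tame family, Lemma 7(iii) bounds its cost independently of $s$.

**Lemma 8.**

*(i) An accepted jump from depth $t$ yields a cap of depth at most $e^{-s/2}t$, together with a frame.*

*(ii) There is an integer $c=c(d)$ with the following property. For every tame family there is $s_1$ such that every jump with $s\ge s_1$ from a $2^{-cs}$-good depth is accepted.*

*Proof.* (i) The acceptance test places the nonempty set $K'\cap5\rho^2B$ in the interior of $5\rho^2B$. By convexity, this set is all of $K'$. So the returned frame is a frame of $K'$.

The map $\exp(-s\widehat V)$ multiplies widths in the first coordinate by $e^{-s}$. In the old frame, the new set therefore has width at most $10\rho^2e^{-s}$, while $K$ has width at least $2$. Hence it is a smaller cap, and the ratio of the depths is at most $5\rho^2e^{-s}\le e^{-s/2}$.

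(ii) Choose $c$ with $2^c>e^{\Lambda+2}$, and put $\gamma=2^{-cs}$. Throughout, $s$ is sufficiently large. Let $V$ satisfy (G1)–(G3). By Lemma 7, all probes succeed and $|E_k(V)|\le2\rho\gamma$. Since $\widehat V-V\in\mathcal U$,
$$
\|\widehat V-V\|\le\kappa\gamma.
$$
In particular, $\|\widehat V\|\le\Lambda+1$ and $\widehat\lambda\le0$.

Put $G=\exp(-\gamma^2\widehat V)$ and $N=s/\gamma^2$, which is an integer. Then $C'=G^{-N}C$, and (G2) gives
$$
\operatorname{dist}(G^{\pm1}z,C)\le\kappa\gamma^3\qquad(z\in K). \tag{8}
$$
For $|j|\le N$, the Lipschitz constant of $G^j$ is at most $e^{(\Lambda+1)s}$. Therefore $N$ errors of the size in (8), each propagated by such a power, sum to at most
$$
N\kappa\gamma^3e^{(\Lambda+1)s}\le\kappa se^{-s}\le\tfrac12. \tag{9}
$$

*Inner inclusion.* Take $z^0\in B$, and let $z^{j+1}$ be the projection of $Gz^j$ onto $C$. If $z^j\in K$, then
$$
(Gz^j)_1\le\tau-(1-e^{-\gamma^2})(\tau-\widehat\lambda)\le\tau-\gamma^2/2,
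$$
so $z^{j+1}\in K$ by (8). All these points therefore lie in $K$, and (9) gives $|G^{-N}z^N-z^0|\le\frac12$. Thus $B\subset C'+\frac12B$. Comparing support functions gives $\frac12B\subset C'$. Since $\tau\ge1$, we get $\frac12B\subset K'$.

*Outer inclusion.* Take $z\in K'$. Put $w^0=G^Nz\in C$, and let $w^{j+1}$ be the projection of $G^{-1}w^j$ onto $C$. The map $G$ sends the half-space $\{z_1\le\tau-\frac12\}$ into itself. So every point $G^{N-j}z$, $0\le j\le N$, lies in this half-space.

If $w^0,\dots,w^{j-1}\in K$, then (8) and (9) give $|w^j-G^{N-j}z|\le\frac12$, whence $w^j\in K$. By induction, $|z|\le|w^N|+\frac12\le2\rho$.

We have shown that $\frac12B\subset K'\subset2\rho B$. Rounding therefore returns a frame, and this frame satisfies $|b|+\rho\|L\|_{\rm op}\le2\rho+2\rho^2<5\rho^2$. The jump is accepted. ∎

## 6. The algorithm and the proof of Theorem 1

We also need a slow step that always works. In (2), lower the level from $\tau$ to $0$. The new cap contains a ball of radius $\frac12$ and lies in $\rho B$, so Rounding finds a frame of it. The depth is multiplied by at most $\rho/(\rho+1)$.

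A **safe step of size $s$** repeats this $\rho s$ times. It multiplies the depth by at most $2^{-s}\le e^{-s/2}$, and costs $O(s\,d^5\log d)$ calls.

> **Algorithm.** Find a frame of $C\cap\{z_1\le1\}$ by Rounding, and set $s=1$. For $i=1,2,\dots$:
>
> - Report the center of the current frame and its certificate (1).
> - Try a jump with step $s$.
> - If it is accepted, keep the new cap and double $s$.
> - If it fails and $s\le i$, take a safe step of size $s$ from the old cap and double $s$.
> - If it fails and $s>i$, keep the old cap and halve $s$.

Call an iteration an *advance* if it doubles $s$. An advance with step $s$ lowers $\log t$ by at least $s/2$. The step is always a power of two. By induction, it is at least $i/2$ at iteration $i$.

Put $\Delta=\log(\rho R/\varepsilon)$. Let $I$ be the number of jumps tried before accuracy $\varepsilon$ is certified. The initial depth is at most $2R$. By (1), each of these jumps starts at depth greater than $2\varepsilon/\rho$.

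Consequently, the steps of all advances before the last iteration sum to at most $2\Delta$. Every step used is either $1$ or twice the step of an earlier advance, so it is at most $4\Delta$.

**Proof of (a).** Match each halving at step $s$ with the most recent advance at step $s/2$. This matching is injective. Hence the steps of all $I$ iterations sum to $O(\Delta)$. An iteration costs $O(s\,d^5\log d)$ calls, and initialization costs $O(d^3\log(2R))$. This proves (a).

**Proof of (b).** Implied constants may now depend on the family. Enlarge $s_1$ so that $2^{-cs_1}\le\gamma_0$. At most $2s_1$ iterations have $s<s_1$.

Fix a power of two $s\ge s_1$. By Lemma 8, a jump with step $s$ can fail only at a $2^{-cs}$-bad depth. By Theorem 6, the logarithms of these depths lie in $m$ intervals of length at most $pcs$.

After a failure at step $s$, the algorithm either takes a safe step of size $s$ or halves the step. In the second case it can return to step $s$ only through an advance at step $s/2$. The values of $\log t$ at distinct failures with step $s$ are therefore at least $s/4$ apart. So there are at most
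$$
M=m(4pc+1)
$$
such failures, and $M$ does not depend on $s$.

Only $O(\log\Delta)$ values of $s$ occur. There are thus $O(\log\Delta)$ failures, and hence $O(\log\Delta)$ halvings. The number of doublings exceeds the number of halvings by at most $\log_2(8\Delta)$. Therefore
$$
I=O(\log\Delta).
$$

Each jump costs $O(1)$ calls. Each safe step follows a failure and has size at most $I$, so the sizes of all safe steps sum to at most $2s_1^2+2MI$. The total number of calls is
$$
O(\log\Delta)=O(\log\log(1/\varepsilon)),
$$
uniformly over the family. ∎

## 7. Proofs of the corollaries

**Corollary 2.** On $\mathbb R\times\mathbb R^n$, put
$$
\Phi(r,x)=\max\{f(x)-2-r,\ |x|-1,\ r-1\}.
$$
This is an instance of (P) with $d=n+1$, $R=4$ and $\ell=f^*-2$. A call to $\Phi$ needs one call to $f$, and tame families of functions $f$ give tame families of functions $\Phi$. Every feasible $(r,x)$ satisfies $f(x)-f^*\le r-\ell$.

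Let $x_N$ come from the reported point with the best certificate after $N$ calls, or be $0$ if there is none yet. Inverting Theorem 1(b) gives the bound on values. The Łojasiewicz inequality in polynomially bounded structures [6] gives
$$
\operatorname{dist}(x,S)\le c\,(f(x)-f^*)^\alpha
$$
on the unit ball, for some $c,\alpha>0$. The bound on distances follows after adjusting $c$ and $q$. ∎

**Corollary 3.** Choose $\eta>0$ with $I-\eta A$ positive definite, and put $Q=(I-\eta A)^{-1}$. Following [9, §5], define
$$
\psi(u)=\tfrac12\langle(Q-I)u,u\rangle+\eta\langle Qb,u\rangle+\min_y\left\{\eta g(y)+\tfrac12|y-u|^2\right\}.
$$
It is shown there that $\psi$ is convex, that
$$
\nabla\psi(u)=Q(u+\eta b)-\operatorname{prox}_{\eta g}(u)
$$
is Lipschitz with constant $1+\|Q\|_{\rm op}$, and that $u\mapsto Q(u+\eta b)$ maps the minimizers of $\psi$ onto the solutions of the composite problem. These facts need only $A\succeq0$.

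The function $\psi$ is semialgebraic. The given ball yields a ball containing one of its minimizers. One oracle call and the Lipschitz constant bound $|\psi|$ on that ball. Rescale and apply Corollary 2. ∎

## 8. Proof of Theorem 4

Put $\delta_k=\exp(-4^{k+2})$, so that $\delta_{k+1}=\delta_k^4$. Start with $f_0(x)=x^2/2$.

Suppose $f_k$ has been constructed, with minimizer $\xi_k$. Let $x_1,\dots,x_{k+1}$ be the first $k+1$ queries of the method on $f_k$. Define
$$
Q_k(x)=\sin(x-\xi_k)\prod_{i=1}^k\sin^2(x-x_i).
$$
We will choose $f_{k+1}$ to be either $f_k$ or $f_k+\delta_kQ_k/4$. Both choices preserve the first $k$ oracle answers, and hence the first $k+1$ queries.

Since $|Q_k''|\le(2k+1)^2$, every function obtained in this way has second derivative in $[\frac12,\frac32]$. In particular, $|\xi_{k+1}-\xi_k|\le\delta_k/2$.

We maintain the condition
$$
|\sin(\xi_i-x_i)|\ge2\delta_i\qquad(1\le i\le k).
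$$
It implies $|\sin(\xi_k-x_i)|\ge\delta_i$ for $i\le k$, so
$$
Q_k'(\xi_k)\ge\prod_{i=1}^k\delta_i^2\ge\delta_k^{8/3}.
$$
The distance between the minimizers of the two candidates thus lies between $\delta_k^{11/3}/6$ and $\frac12$. Since $|\sin(\alpha-\beta)|\le|\sin\alpha|+|\sin\beta|$, one of these minimizers $\xi$ satisfies
$$
|\sin(\xi-x_{k+1})|\ge\delta_k^{11/3}/24\ge2\delta_{k+1}.
$$
Choose the corresponding candidate.

For complex $x$ we have $|Q_k(x)|\le e^{(2k+1)|\operatorname{Im}x|}$. Hence $f_k$ converges locally uniformly on $\mathbb C$ to an entire function $f$, with $\frac12\le f''\le\frac32$ on $\mathbb R$. The method makes the queries $x_1,x_2,\dots$ on $f$. The minimizer $\lim\xi_k$ is at distance at least $\delta_k$ from $x_k$. Therefore $f(x_k)-\min f\ge\delta_k^2/4$. ∎

The function $f$ is tame, satisfies $|f|\le1$ on $[-1,1]$, and has its minimizer in that interval. Any method can be made to query the points it reports by at most doubling its calls. Thus no deterministic method that generates a single sequence of approximations can replace $O(\log\log(1/\varepsilon))$ by $o(\log\log(1/\varepsilon))$ on all tame convex functions.
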